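Claude

*Autonomous unpublished manuscript*

Géométrie algébrique / *Algebraic Geometry*

# Mirror symmetry for the cohomology rings of Hitchin systems

**Abstract.** Hausel and Thaddeus predicted that the moduli spaces of SL(n)- and PGL(n)-Higgs bundles have the same stringy Hodge numbers, and this is now a theorem. We prove that the agreement extends to products: the cohomology ring of the first space is isomorphic to the orbifold cohomology ring of the second, twisted by discrete torsion. The result holds in every rank, for every parabolic type with generic weights, and for every Langlands dual pair of quotients of SL(n). It also holds for Chow rings and for motives.

***Symétrie miroir pour les anneaux de cohomologie des systèmes de Hitchin***

**Résumé.** *Nous démontrons une forme multiplicative de la symétrie miroir de Hausel et Thaddeus, en tout rang, pour tout type parabolique à poids génériques et pour tout couple de quotients de SL(n) duaux au sens de Langlands. Elle vaut en cohomologie, pour les anneaux de Chow et pour les motifs.*

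## Version française abrégée

Soit $M^c$ l'espace de modules des fibrés de Higgs paraboliques stables de rang $n$ et de degré $c$, à déterminant fixé, à trace nulle et à poids génériques, sur une courbe de genre $g\ge2$. Le groupe $\Gamma$ des points de $n$-torsion de la jacobienne y opère. Notons $e$ le pgcd des multiplicités des drapeaux, et $\rho$ la torsion discrète associée à l'accouplement de Weil.

**Théorème 1.** – *Soient $\Gamma_1,\Gamma_2\subset\Gamma$ l'orthogonal l'un de l'autre, et $a,a'$ premiers à $e$. Les algèbres graduées $H^*_{\rm orb}(M^c/\Gamma_1,a\rho)$ et $H^*_{\rm orb}(M^d/\Gamma_2,a'\rho)$ sont isomorphes. Il en va de même des anneaux de Chow.*

La théorie de Springer permet de supposer les courbes spectrales intègres. Une transformation de Fourier–Mukai change alors les classes tautologiques en opérateurs de Hecke. Ceux-ci se localisent sur un revêtement étale de la courbe, où une seconde transformation redonne les classes tautologiques. Les autres produits s'annulent pour des raisons de degré.

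---

This note concerns products in the mirror symmetry of Hitchin systems. Hausel and Thaddeus [12] conjectured that the moduli spaces of SL(n)- and PGL(n)-Higgs bundles have equal stringy $E$-polynomials, and proved it for $n=2,3$. Each side of their equality records the Hodge numbers of a graded ring. We show that the two rings are isomorphic.

Let $C$ be a smooth complex projective curve of genus $g\ge2$, with canonical bundle $K$ and Jacobian $J$. Let $n\ge2$ and $\Gamma=J[n]$. Fix a reduced divisor $D$ of degree $s\ge1$ and, at each $p\in D$, a type of flag, with multiplicities $n_{p,j}$ adding up to $n$. Flags may be trivial, so ordinary Higgs bundles are included. Let $e$ be the greatest common divisor of all the $n_{p,j}$. Parabolic weights are *generic* in degree $c$ if no numerical type of a proper subbundle has the same parabolic slope. This forces $(c,e)=1$, and for trivial flags it just means $(c,n)=1$.

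For generic weights, let $M^c$ be the moduli space of stable parabolic Higgs bundles $(E,\phi)$ of rank $n$ and degree $c$, with fixed determinant, ${\rm tr}\,\phi=0$, and residues that vanish on the graded pieces of the flags. It is smooth and symplectic, and $\Gamma$ acts on it by tensor product.

The Weil pairing attaches a character $\kappa_\gamma$ of $\Gamma$ to each $\gamma\in\Gamma$. It is the commutator of the discrete torsion $\rho\in H^2(\Gamma,U(1))$ of [12]. For a subgroup $\Gamma_1$ and an integer $a$, put
$$H^*_{\rm orb}(M^c/\Gamma_1,a\rho)=\bigoplus_{\gamma\in\Gamma_1}H^{*-2F(\gamma)}\big((M^c)^\gamma,\mathbf C\big)_{\kappa_\gamma^a|\Gamma_1}.$$
The subscript denotes an isotypic part, and the fermionic shift $F(\gamma)$ is half the codimension of the fixed locus. This space carries the twisted Chen–Ruan product [25], and the same construction works for Chow groups [17]. The product is graded, and the sector $\gamma=1$ acts on the others by restriction and multiplication.

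The equality of Hodge numbers, in the form given to it in [13], was proved for all $n$ by Groechenig, Wyss and Ziegler [10]. It was lifted to Hodge structures by Maulik and Shen [21], to motives by Hoskins and Pepin Lehalleur [16], and to $K$-theory by Groechenig and Shen [9]. Parabolic Hodge numbers were treated in [7,26,27]. These comparisons are all additive. As to products, the tautological ring is known to be independent of the degree [4]. Wen [29] has shown, without parabolic structure, that the perverse filtration of $M^c$ is multiplicative and that products of $\Gamma$-variant classes vanish. To our knowledge the rings of the two mirror partners have not been compared.

**Theorem 1.** – *Let $\Gamma_1,\Gamma_2\subset\Gamma$ be each other's annihilators for the Weil pairing. Form $M^c$ and $M^d$ with the same multiplicities and any generic weights, and let $a,a'$ be prime to $e$. There are isomorphisms of graded $\mathbf C$-algebras*
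$$H^*_{\rm orb}(M^c/\Gamma_1,a\rho)\cong H^*_{\rm orb}(M^d/\Gamma_2,a'\rho),\qquad CH^*_{\rm orb}(M^c/\Gamma_1,a\rho)\cong CH^*_{\rm orb}(M^d/\Gamma_2,a'\rho),$$
*the first of which preserves the Hodge bigrading. The orbifold Chow motives, with complex coefficients, are also isomorphic as algebras. Either moduli space may be replaced by its de Rham counterpart.*

For $\Gamma_1=1$ and $\hat M^d=M^d/\Gamma$ this gives
$$H^*(M^c,\mathbf C)\cong H^*_{\rm orb}(\hat M^d,c\rho)\quad\text{as rings}.$$
Passing to Hodge numbers yields Theorems 2 and 3 of [12] in every rank. The choice $\Gamma_1=J[l]$, $\Gamma_2=J[n/l]$ gives the dual groups ${\rm SL}(n)/\mu_l$ and ${\rm SL}(n)/\mu_{n/l}$. We expect the analogue for dual groups of other types, but do not prove it. Nor do we treat the singular spaces attached to non-generic weights.

The main point is to compare the two sides as modules over the tautological classes. We first reduce to integral spectral curves, following an idea of [11] that is also used in [23,29]. We then compose two Fourier–Mukai transforms, one on $C$ and one on an étale cover. The relation between Poincaré sheaves and such covers has been studied in [6,9,29]. The new step is the calculation showing that the composite commutes exactly with all tautological classes.

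&nbsp;

For a smooth variety $V$, let $A(V)$ stand either for $CH^*(V)_{\mathbf C}$ or for the lowest weight part $\bigoplus_kW_kH^k(V,\mathbf C)$, with $H^k$ placed in degree $k/2$. In both cases restriction to an open set is onto. All our maps are built from algebraic correspondences. They are therefore defined on $A(V\times Z)$ for every smooth projective $Z$, and commute with correspondences in $Z$. We usually suppress $Z$.

If $\Lambda$ is a line bundle with a trivialized power, $A(V,\Lambda)$ denotes the group with coefficients in the associated local system, that is, an eigenspace in $A$ of the cyclic cover. Signs written $\pm$ depend only on conventions, never on the data, and will not matter.

Call a smooth quasi-projective variety with a $\mathbf C^*$-action *semiprojective* if the fixed locus is projective and all limits at $0$ exist.

**Lemma 1.** – *Let $V$ be semiprojective.*

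1. *Its cohomology is pure, and its motive is $\bigoplus h(F)(-l_F)$, summed over the fixed components. If $V$ has a symplectic form of weight one, then $l_F+\dim F=\frac12\dim V$.*
2. *Let $V\to\mathfrak t$ be a smooth equivariant map to a vector space of weight one. For $U\subset\mathfrak t$ open and $\mu\in U$, the restrictions $A(V)\to A(V_U)\to A(V_\mu)$ are bijective.*

*Proof.* – The first part is the Białynicki-Birula decomposition [15, Appendix A], where $l_F$ is the codimension of the attracting set. The symplectic form pairs the tangent weights $k$ and $1-k$, which gives the formula. When $\mathfrak t$ is a line, $A(V)\to A(V_\mu)$ is bijective by [15, Appendix B]. The general case follows by cutting down with hyperplanes to a line through $\mu$. Finally, $A(V)\to A(V_U)$ is onto. ∎

Let $\mathbf M^c$ be defined like $M^c$, but without fixing determinant or trace. Put $N=K(D)$ and $\omega=c_1(N)/\deg N$. We may take the determinant defining $M^c$ to have class $c\omega$. With $E$ the universal bundle and $\int_C$ the push-forward along $C$, set
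$$\nu=\frac1n\int_Cc_1(E)\,\omega,\qquad \xi={\rm ch}(E)\exp\Big(-\nu-\frac{\deg E}{n}\,\omega\Big).$$
The *tautological classes* are the homogeneous components of $\xi$ and of the ${\rm ch}({\rm Gr}_jE_p)e^{-\nu}$. They do not depend on how $E$ is normalized. A map is *tautologically linear* if it commutes with multiplication by them, $C$ being used as a factor of $Z$.

Choose an ordered set of labels $I=\coprod I_{p,j}$ with $|I_{p,j}|=n_{p,j}$. Let $\lambda:I\to D$ be the projection, and $W$ the product of the symmetric groups of the $I_{p,j}$. Let $\mathfrak t\subset\mathbf C^I$ be the hyperplane where the coordinates add up to zero. Let $U\subset\mathfrak t$ be the set where they are distinct and no proper nonempty subset of them adds up to zero.

Let $X^c$ parametrize triples $(E,\phi,\mu)$, where $E$ has rank $n$ and degree $c$, $\phi:E\to E\otimes N$, $\mu\in U$, and the residue at $p$ has eigenvalues $\mu_i$ for $i\in\lambda^{-1}(p)$. The group $W$ acts by relabelling. By the residue theorem, every spectral curve $\Sigma$ is integral. Hence $X^c$ is a relative compactified Jacobian. Its base $B$ is the product of $U$ with an affine space of dimension $\mathsf g$, the arithmetic genus of $\Sigma$. In particular ${\rm Pic}\,B=0$.

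Each label gives a section $s_i$ of the family of spectral curves and an eigenline $\mathcal L_i$. On $X^c$ we count the classes $x_i=c_1(\mathcal L_i)-\nu$ as tautological. The deformation complex ${\rm End}\,E\to{\rm End}\,E\otimes N$ has $\mathbf H^0=\mathbf C$ and $\mathbf H^2=0$. So $X^c$ is smooth, and if $\sum a_zz$ is a divisor of $N$, then in $K$-theory
$$T_X=1+\sum a_z\,{\rm End}\,E_z.\tag{1}$$

**Lemma 2.** – *For $\Lambda$ pulled back from ${\rm Pic}^c(C)$, there is a natural isomorphism $A(\mathbf M^c,\Lambda)\cong A(X^c,\Lambda)_{\rm sgn}$, raising degrees by $\mathsf g-\frac12\dim\mathbf M^c$. It is tautologically linear, with ${\rm ch}({\rm Gr}_jE_p)e^{-\nu}$ corresponding to $\sum_{i\in I_{p,j}}e^{x_i}$.*

*Proof.* – Let $\mathbf M'$ be the space of stable parabolic Higgs bundles whose residues merely preserve the flags. Its Hitchin map is proper [30]. Consider the map taking the graded residues, with values in the adjoint quotient stack of the trace-zero part of $\bigoplus\mathfrak{gl}(n_{p,j})$. This map is smooth, because the obstruction space for fixed residues is dual to the scalar endomorphisms and imposes only the trace condition.

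Let $\mathbf M''\to\mathbf M'$ be the pull-back of the Grothendieck–Springer resolution. Then $\mathbf M''$ is semiprojective and smooth over $\mathfrak t$, and $\mathbf M''_U=X^c$. Lemma 1, applied to the cyclic covers, identifies $A(X^c,\Lambda)$ with $A(\mathbf M''_0,\Lambda)$.

The group $W$ acts on the latter by the specializations of its graphs. These cycles are pulled back from the Steinberg variety. There their alternating sum is $\pm[\mathcal B\times\mathcal B]$, where $\mathcal B$ is the flag variety [5, Chapter 3]. Let $j$ be the inclusion in $\mathbf M''_0$ of the $\mathcal B$-bundle $\varpi$ over $\mathbf M^c$. Its normal bundle is the relative cotangent bundle. Thus
$$j_*\varpi^*\varpi_*j^*=\pm\sum_w{\rm sgn}(w)\,w,\qquad \varpi_*j^*j_*\varpi^*=\pm|W|.$$
So $j_*\varpi^*$ is an isomorphism onto the sign part. Linearity follows from the projection formula. ∎

The next lemma is due, in cohomology, to Markman [20] and to Lee and Lee [19]. We recall the argument in order to include Chow groups.

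**Lemma 3.** – *Every element of $A(M^c\times Z)^\Gamma$ is a sum of classes $\int_{C^k}t\cdot v$, with $t$ a product of tautological classes and $v\in A(C^k\times Z)$.*

*Proof.* – Fix $\mu\in U$, and blow up the ruled surface completing $N$ at the points $\mu_i$. On the resulting surface $\mathbb S$, the proper transforms of the spectral curves miss an anticanonical divisor, and $X_\mu$ is an open subset of a moduli space of stable sheaves. The class of these curves meets each exceptional curve once. So after a twist making the Euler characteristic nonzero, and for a generic polarization, that moduli space is fine and projective. Let $\bar X$ be a resolution of the closure of $X_\mu$.

For $F\in X_\mu$ and $F'\in\bar X$, both ${\rm Hom}(F,F')$ and ${\rm Ext}^2(F,F')$ vanish off the diagonal. Markman's Chern class calculation [20, Lemma 4], which is valid for cycles, shows that the diagonal in $X_\mu\times\bar X$ is $c_{2\mathsf g}(-R{\rm Hom}(F,F'))$. The Chern character of the universal sheaf on $X_\mu\times\mathbb S$ is a polynomial in tautological classes and classes from $\mathbb S$. Extend a given class to $\bar X\times Z$, apply the diagonal, and expand by Riemann–Roch. This proves the assertion for $X_\mu$.

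It follows for $\mathbf M''$ by Lemma 1, and for $\mathbf M^c$ because $\varpi_*j^*$ is onto. Finally, $\mathbf M^c=(M^c\times J\times H^0(K))/\Gamma$, so $A(\mathbf M^c)\to A(M^c)^\Gamma$ is onto. ∎

&nbsp;

We now turn to the Poincaré sheaf. Regard points of $X$ as torsion-free sheaves of rank one on spectral curves, and write $\langle\,,\rangle$ for the Deligne pairing. We use three known facts.

- Arinkin [1] (see also [23] for families) extends $\langle F,G\rangle^{-1}$ to a canonical symmetric sheaf $\mathcal P(F,G)$. This sheaf and its dual are flat over each factor, with maximal Cohen–Macaulay fibres. The kernel $\mathcal P$ is invertible, with inverse $\mathcal P^\vee[\mathsf g]$.
- For a line bundle $F_0$ one has $\mathcal P(F\otimes F_0,G)=\mathcal P(F,G)\otimes\langle F_0,G\rangle^{-1}$ [1]. For an effective divisor $\Theta$ in the smooth locus, $\langle\mathcal O(\Theta),G\rangle=\det(G|_\Theta)\otimes\det(\mathcal O_\Theta)^{-1}$.
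- As $X$ is smooth, the curves of cogenus $\delta$ have codimension at least $\delta$ in $B$ [22, §4].

Strictly speaking, $\mathcal P$ lives on the moduli stacks, and has weight $-\deg G$ for the scalar automorphisms of $F$. These stacks are trivial gerbes, since each $\mathcal L_i$ has weight one. The Chern character of a sheaf of weight $w$ is always multiplied by $e^{-w\nu}$. This makes it a class on the moduli space, independent of any choice of label.

Let $L$ be a line bundle on $C$ of order $m$, with $L^m$ trivialized, and let $\pi:\tilde C\to C$ be the associated cover. Put $r=n/m$. Let $Y^d$ be the disjoint union of the spaces $X^d$ for the curve $\tilde C$ and rank $r$, over all lifts $\tilde\lambda:I\to\pi^{-1}D$ with $r$ labels at each point. It is empty if $m\nmid n$. Its spectral curves $\tilde\Sigma$ have genus $\tilde{\mathsf g}$ and map birationally onto spectral curves $\Sigma$.

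Direct image defines $\iota:Y^d\to X^d$. On $Y$ we write $\tilde E$ for the universal bundle and $E=\pi_*\tilde E$. The class $\nu$ is the same on $C$ and $\tilde C$, and $\xi$ is the push-forward of its analogue on $\tilde C$.

The proof of the following estimate is adapted from [1, §7].

**Lemma 4.** – *Fix $\tilde\Sigma$ and a sheaf $\tilde G$ on it. Let $\mathcal T$ be obtained by tensor operations from the $\mathcal L_i$ and finitely many fibres $\tilde E_y$. The sheaves $G$ on $\Sigma$ for which*
$$R\Gamma\big(L\iota^*\mathcal P(\cdot,G)\otimes^L\mathcal T\otimes^L\mathcal P^\vee(\cdot,\tilde G)\big)\ne0$$
*lie in a countable union of sets of dimension at most $\delta(\Sigma)$.*

*Proof.* – Let $\Sigma^0$ be the smooth locus of $\Sigma$, with the points above $D$ and above the finitely many $\pi(y)$ removed. The translations $F\mapsto F(-z)$, for $z\in\Sigma^0$, preserve $\mathcal T$. They multiply the complex by the line $G_z\otimes\tilde G_z^{-1}$.

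A nonzero cohomology group $V$ is finite-dimensional. We obtain an isomorphism between $V\otimes(G\otimes\tilde G^{-1})|_{\Sigma^0}$ and a trivial bundle. Taking determinants shows that $G\otimes\tilde G^{-1}$ is torsion on $\Sigma^0$. This leaves countably many possibilities for the pull-back of $G$, modulo torsion, to the normalization. That pull-back is equivariant for the Jacobian of $\Sigma$, so its fibres have dimension at most $\delta(\Sigma)$. ∎

For $0\le k\le n$, let $\mathcal H$ parametrize triples $(F,x,F')$, where $F\in Y^q$, $x\in C$, and $F'\subset F$ has quotient of length $k$ killed by the ideal of $x$. Let $f$ and $f'$ be its maps to $Y^q\times C$ and $Y^{q-k}$. Write $k_y$ for the length of the quotient above $y\in\pi^{-1}(x)$. Then $\mathcal H$ lies in the bundle of products of Grassmannians of sequences $0\to S_y\to\tilde E_y\to Q_y\to0$. It is cut out by the section of $\bigoplus_y{\rm Hom}(S_y,Q_y)\otimes N$ induced by $\phi$. For $m=1$ all this applies to $X$.

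**Lemma 5.** – *This section is regular, and*
$$Rf_*\Big(f'^*\mathcal P\otimes N^{-\sum k_y(k_y-1)/2}\Big)\cong\mathcal P\otimes{\textstyle\bigwedge^k}E,\tag{2}$$
*where $E$ is the universal bundle on the second factor, evaluated at $x$.*

For compatibilities of this kind with $k=1$, see [8,28].

*Proof.* – Let $V\subset Y^q\times C$ be the open set where either $F$ is a line bundle or $\tilde\Sigma$ is smooth above $x$. Over $V$ we have $F'=F\otimes I_\Theta$, where $\Theta$ is a subscheme of length $k$ of the fibre of $\tilde\Sigma$ above $x$. Such subschemes correspond to monic factors of the characteristic polynomials. Hence $f$ is finite and flat over $V$, and the power of $N$ in (2) is $\det\mathcal O_\Theta$.

Where $\tilde\Sigma$ is smooth above $x$, formula (2) therefore says that $\bigwedge^kE\to f_*\det(G|_\Theta)$ is an isomorphism. This holds because $\bigwedge^k(R[t]/P)$ is free of rank one over the algebra of monic factors of degree $k$ of a monic polynomial $P$ [18]. The remaining part of $V$ has codimension at least two, and both sides of (2) are maximal Cohen–Macaulay over $V$. So (2) holds over $V$.

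Let $\mathcal K$ be the kernel on $Y^q\times C\times Y^{q-k}$ obtained by composing $\mathcal P\otimes\bigwedge^kE$ with the inverse of $\mathcal P$. We must identify $\mathcal K$ with the direct image of the line bundle on $\mathcal H$ occurring in (2). We have just done so over $V$.

Off $V$, on curves of cogenus $\delta$, the point $x$ has finitely many values and $F$ varies in dimension at most $\tilde{\mathsf g}-1$. On the support of $\mathcal K$, the sheaf $F'$ then varies in dimension at most $\delta$, by Lemma 4 for the trivial cover of $\tilde C$. The same holds on the image of $\mathcal H$, where $F'$ and $F$ agree away from $x$. These curves have codimension at least $\delta$. So off $V$ both sets have dimension at most $\dim Y-1$, whereas over $V$ they have dimension $\dim Y+1$.

The map from $\mathcal H$ to its image is proper. Its fibres are countable, since two embeddings of $F'$ differ by a unit on the complement of the fibre above $x$. It is therefore finite. Thus $\mathcal H$ has the expected dimension, and the section is regular.

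The kernel $\mathcal K$ has cohomology in degrees $\le0$. Since $\mathcal P$ is Cohen–Macaulay, Grothendieck duality shows that the dual of $\mathcal K$ has cohomology in degrees $\le\dim Y$. So $\mathcal K$ is locally a free complex of length $\dim Y$, with support of codimension $\dim Y$. By the acyclicity lemma it is a Cohen–Macaulay sheaf. The two kernels are now Cohen–Macaulay sheaves which agree outside codimension two in their supports, so they are isomorphic. ∎

&nbsp;

We come to the central statement. Let $\Lambda=\langle L,G\rangle^{-1}$, a line bundle on $X^c$ whose $m$-th power is trivialized. Up to a constant line it equals $\langle L,\det E\rangle^{-1}$, where the pairing is now taken on $C$. Scalar automorphisms of $L$ act on it with weight $-b$, where
$$b=\deg G=c+\tfrac12n(n-1)\deg N.$$
In particular the deck group $\mu_m$ acts on $A(X^c,\Lambda^{\pm1})$ by a character.

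**Proposition.** – *For all $c$ and $d$ there is a tautologically linear map $A(Y^d)\to A(X^c,\Lambda^{\pm1})$, homogeneous of degree $\mathsf g-\tilde{\mathsf g}$, which is bijective on the $\mu_m$-eigenspace of that character. It commutes with all isomorphisms of the data $(C,D,\lambda,L)$, including relabellings.*

*Proof.* – Let $\alpha$ be the automorphism $\otimes L$ of $X^q$. An isomorphism $F\otimes L\cong F$ whose $m$-th power is $1$ is the same as a structure of $\pi_*\mathcal O$-module. Thus $Y^q$ is a $\mu_m$-torsor over the fixed locus of $\alpha$, as in [24]. The torsor is trivialized by prescribing the lift of one label.

Write ${\rm ch}_\alpha$ for the localized Chern character on a fixed locus, with eigensheaves weighted by their eigenvalues. Let ${\rm td}_\alpha$ be the multiplicative class which equals ${\rm td}$ on the fixed part of a bundle and $1/{\rm ch}_\alpha(\lambda_{-1}\mathcal V^\vee)$ on its moving part $\mathcal V$. By (1), the constant term of ${\rm td}_\alpha(X)$ is the same positive number on every component, so there is a preferred square root. For an equivariant kernel $\mathcal K$ on $V_1\times V_2$, with support proper over both factors, put
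$$v(\mathcal K)={\rm ch}_\alpha(\mathcal K)\sqrt{{\rm td}_\alpha(V_1)}\sqrt{{\rm td}_\alpha(V_2)}.$$
By the Lefschetz–Riemann–Roch theorem [2], $v$ turns composition of kernels into composition of correspondences.

*Step 1: construction.* Let $\tilde X\to X^c$ be the cyclic cover defined by $\Lambda$, with $\alpha$ acting trivially on it. Since $\alpha^*\mathcal P=\mathcal P\otimes\Lambda$, the pull-back of $\mathcal P$ to $X^q\times_B\tilde X$ is equivariant. Its class $v(\mathcal P)$ is intrinsically defined on $Y^q\times_B\tilde X$, and gives an operator $P_q$.

Compose $\mathcal P$ with $\mathcal P^\vee[\mathsf g]$ in both orders. On $\tilde X\times\tilde X$ we obtain the sum of the structure sheaves of the graphs of the deck transformations $\zeta$. There $\alpha$ acts by a constant times $\zeta^{\pm1}$. The resulting correspondence is a nonzero multiple of the projector onto $A(X^c,\Lambda^{\pm1})$.

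On $X^q\times X^q$ we obtain the sum of the structure sheaves of the graphs of the $\alpha^j$. The diagonal action of $\alpha$ is by the same constant on each, because it commutes with the action on one factor, which permutes them cyclically. The resulting correspondence is a nonzero multiple of the diagonal of the fixed locus.

Hence $P_q$ maps one eigenspace of $A(Y^q)$ isomorphically onto $A(X^c,\Lambda^{\pm1})$, and kills the others. If $Y$ is empty we are done. Otherwise the Poincaré sheaf of $Y$ itself gives an isomorphism $P'_q:A(Y^q)\to A(Y^d)$. Put $T_q=P_q\,(P'_q)^{-1}$. This construction is canonical, so $T_q$ has the asserted equivariance.

*Step 2: localization of the Hecke operators.* The isomorphism (2) for $X$ is $\alpha$-equivariant. This can be checked on the dense open set where it follows from the bilinearity of the Deligne pairing. The fixed locus of the Hecke scheme of $X$ lifts to the Hecke scheme $\mathcal H$ of $Y$, and the fixed part of the defining section is the one cutting out $\mathcal H$.

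Put $w_k={\rm ch}(\bigwedge^kE)e^{-k\nu}$. Applying Riemann–Roch to (2), for $X$ and for $Y$, gives
$$P_{q-k}\,h_k=w_k\,P_q,\qquad P'_{q-k}\,h'_k=w_k\,P'_q.\tag{3}$$
Here $h_k$ and $h'_k$ map $A(Y^q)$ to $A(Y^{q-k}\times C)$, and each is given by $[\mathcal H]$ times a characteristic class. We compute the ratio of these two classes.

The virtual tangent bundle of $f$ for $X$ is $T_f={\rm Hom}(S,Q)(1-N)$. Its moving part is $\Omega=\mathcal V(1-N)$, where $\mathcal V=\bigoplus_{y\ne y'}{\rm Hom}(S_y,Q_{y'})$ has rank
$${\rm rk}\,\mathcal V=k(n-r)-k^2+\sum k_y^2.$$
Let $\mathfrak n$ be the normal bundle of the fixed locus, and let $b'=d+\frac12n(r-1)\deg N$ be the degree of the sheaves in $Y^d$. Since $f^*\nu-f'^*\nu=k\omega/n$, the ratio is
$${\rm td}_\alpha(\Omega)\left(\frac{{\rm td}_\alpha(f^*\mathfrak n)}{{\rm td}_\alpha(f'^*\mathfrak n)}\right)^{1/2}\exp\left(\frac{\sum k_y^2-k^2}{2}\,c_1(N)+\frac{(b-b')k}{n}\,\omega\right).\tag{4}$$

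Let $\epsilon_z\in K(C)$ be the class of the point $z$. Then $\epsilon_z^\vee=-\epsilon_z$, $\epsilon_z^2=0$ and $\sum a_z\epsilon_z=N-1$. On the Hecke scheme, $E'_z=E_z-\epsilon_zQ$ and $\epsilon_zE_z=\epsilon_z(S+Q)$. Hence
$${\rm End}\,E'_z-{\rm End}\,E_z=\epsilon_z\big({\rm Hom}(Q,S)-{\rm Hom}(S,Q)\big).$$
By (1), $f'^*T_X-f^*T_X=T_f+T_f^\vee$ in equivariant $K$-theory. Taking moving parts gives $f'^*\mathfrak n-f^*\mathfrak n=\Omega+\Omega^\vee$.

Each eigencomponent of $\Omega$ has rank zero, so ${\rm td}_\alpha(\Omega^\vee)={\rm td}_\alpha(\Omega)e^{-c_1(\Omega)}$. The first two factors of (4) therefore multiply to
$$e^{c_1(\Omega)/2}=\exp\big(-\tfrac12\,{\rm rk}\,\mathcal V\cdot c_1(N)\big).$$
Now insert the rank of $\mathcal V$, and use $b-b'=c-d+\frac12n(n-r)\deg N$. All dependence on the $k_y$ cancels, and (4) equals $\exp(k(c-d)\omega/n)$. So (3) gives
$$w_k\,e^{-kc\omega/n}\,T_q=T_{q-k}\,w_k\,e^{-kd\omega/n}.\tag{5}$$

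*Step 3: linearity.* The translation $F\mapsto F(-s_i)$ commutes with $\alpha$, preserves $\nu$, and multiplies $\mathcal P$ by the line $\mathcal L_i$ on the second factor. Hence $T_{q-1}=e^{x_i}T_qe^{-x_i}$.

Put $T=T_0$. By (5), $T$ commutes with all exterior powers of the class with Chern character $\xi e^{-x_i}$. By Newton's formulae it commutes with all Adams operations of that class, and so with each homogeneous component of $\xi e^{-x_i}$. Multiplying the component of degree one by $\omega$ and integrating over $C$ gives $-nx_i$. So $T$ commutes with $x_i$, and then with each component of $\xi$.

*Step 4: the grading.* Put $\delta_0=\mathsf g-\tilde{\mathsf g}$, so that $\dim X-\dim Y=2\delta_0$. In the composite defining $T$, the classes inserted on the middle factor are polynomials in the Chern classes of the $\mathcal L_i$ and of finitely many $\tilde E_y$. This follows from (1) and the definition of $\nu$. They are thus linear combinations of Chern characters of bundles $\mathcal T$ as in Lemma 4.

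By Riemann–Roch, $T$ is then a combination of localized Chern characters of direct summands of composite kernels, multiplied by classes from the outer factors. By the flatness of $\mathcal P$, the derived fibres of these kernels are the complexes of Lemma 4.

The curves $\tilde\Sigma$ of cogenus $\delta$ have codimension at least $\delta$, and their images have cogenus $\delta+\delta_0$. So the supports have dimension at most $\dim Y+\delta_0$. It follows that $T$ raises degrees by at least $\delta_0$. The same argument with the dual kernels shows that its inverse lowers degrees by at most $\delta_0$.

The component of $T$ of degree $\delta_0$ is therefore still bijective on the eigenspace. It is equivariant, and it commutes with every homogeneous class with which $T$ commutes. This is the required map. ∎

&nbsp;

*Proof of Theorem 1.* – For a subgroup $H\subset\Gamma$, let $C_H\to C$ be the étale cover with algebra $\bigoplus_{h\in H}h$. Its deck group $\Pi_H$ has character group $H$. Define $Y_H^c$ as $Y^c$ was defined above.

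Let $\mathbf Y^c_H=\coprod_\tau\mathbf Y_\tau$ be the moduli space of stable parabolic Higgs bundles of degree $c$ on $C_H$ whose direct images have our rank and multiplicities. The weights are pulled back from $C$, and remain generic. The index $\tau$ runs over the ways of dividing each $n_{p,j}$ among the points above $p$. Both spaces are empty unless $|H|$ divides $n$.

Direct image preserves stability. For $H=\langle\gamma\rangle$ it makes $\mathbf Y_H^c$ a $\Pi_H$-torsor over $(\mathbf M^c)^\gamma$. Write $\Lambda_\beta=\langle\beta,\det E\rangle$ for $\beta\in\Gamma$.

*Step 1: removing the labels.* The types $\tau$ are the $W$-orbits of lifts of $\lambda$. An element $\sigma\in\Pi_H$ fixing $\tau$ lifts to a permutation of $I$ that preserves each $I_{p,j}$ and respects the order of the labels above each point. This permutation generates a free action of $\langle\sigma\rangle$, so its sign is $\varepsilon_H(\sigma)$, where
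$$\varepsilon_H=\Big(\prod_{h\in H}h\Big)^{ns/|H|}.$$
Apply Lemma 2 on $C_H$ to one lift in each orbit of $W\times\Pi_H$. For $\psi\in H$ we obtain
$$A(Y^c_H,\Lambda_\beta)_{{\rm sgn}\otimes\psi}\cong A(\mathbf Y^c_H,\Lambda_\beta)_{\psi\varepsilon_H}.\tag{6}$$

*Step 2: the sectors.* Take $\gamma,\beta\in\Gamma$ and $H=\langle\gamma,\beta\rangle$. Let $m$ be the order of $\gamma$, and put $r=n/m$ and $m'=|H|/m$. Apply the Proposition on $C_{\langle\gamma\rangle}$, in rank $r$, with $L$ the pull-back of $\beta$. The associated cover is $C_H$.

An element $\sigma\in\Pi_H$ acts on $L$ by $\beta(\sigma)$ times the natural linearization. The equivariance in the Proposition therefore gives, for $\psi\in\langle\gamma\rangle$,
$$A(Y^c_{\langle\gamma\rangle},\Lambda_\beta)_\psi\cong A(Y^d_H)_{\psi\beta^{\pm b}},\qquad b=c+\tfrac12n(r-1)\deg N,$$
compatibly with $W$. If $|H|\nmid n$, both sides vanish. Otherwise, multiplying over the cosets of $\langle\gamma\rangle$ gives
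$$\varepsilon_H=\varepsilon_{\langle\gamma\rangle}\,\beta^{ns(m'-1)/2}=\varepsilon_{\langle\gamma\rangle}\,\beta^{b-c}.$$
For the second equality, note that $\deg N\equiv s\pmod2$. Moreover, if $r-m'$ is odd then $n/|H|$ is even, so that $\beta^{n/2}=1$. Thus (6) yields
$$A(\mathbf Y^c_{\langle\gamma\rangle},\Lambda_\beta)_\psi\cong A(\mathbf Y^d_H)_{\psi\beta^{\pm c}}.$$

On $\mathbf Y^c_{\langle\gamma\rangle}$, the bundle $\Lambda_\gamma$ is the Deligne pairing of $\det\tilde E$ with the pull-back of $\gamma$, up to a constant line. That pull-back has a tautological trivialization. Hence $\Lambda_\gamma$ is trivialized by a flat section on which the deck group acts by $\gamma^{\pm c}$. We obtain a tautologically linear isomorphism
$$A\big((\mathbf M^c)^\gamma,\Lambda_\beta\otimes\Lambda_\gamma^a\big)\cong A(\mathbf Y^d_H)_{\gamma^{\pm ac}\beta^{\pm c}}.\tag{7}$$
It preserves the centred degree, that is, the degree minus half the dimension.

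*Step 3: fixing the determinant.* The left side of (7) is the isotypic part of $A((M^c)^\gamma\times J)$ for the character $(\kappa_\beta\kappa_\gamma^a)^{\pm1}$. On $M^c\times J\times C$, the component of degree one of $\xi$ is $n\ell$, where $\ell$ is a normalized Poincaré class. The class $\theta=-\frac12\int_C\ell^2$ is a symmetric principal polarization, so $\theta^g/g!$ is the class $[0]$ of the origin of $J$ [3].

Thus (7) commutes with multiplication by $[0]$. On the left, the image of this multiplication is a copy of the same isotypic part of $A((M^c)^\gamma)$. Put $V(H,\psi)=[0]\cdot A(\mathbf Y^d_H)_\psi$, graded by the centred degree plus $\frac12\dim M^d$. We conclude that
$$A\big((M^c)^\gamma\big)_{\kappa_\beta\kappa_\gamma^a}\cong V\big(\langle\gamma,\beta\rangle,\gamma^{\pm ac}\beta^{\pm c}\big),$$
where the left side carries its orbifold grading.

The characters of $\Gamma$ that agree with $\kappa_\gamma^a$ on $\Gamma_1$ are the $\kappa_\beta\kappa_\gamma^a$ with $\beta\in\Gamma_2$. The stabilizer of a type $\tau$ in $\Pi_H$ has order dividing $e$, so $V(H,\psi)$ depends only on $\psi$ modulo $e$-th powers. The exponents $\pm ac$ and $\pm c$ are prime to $e$, and hence congruent modulo $e$ to integers prime to $n$. Replacing $\gamma$ and $\beta$ by the corresponding powers, we find a graded, tautologically linear isomorphism
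$$A_{\rm orb}(M^c/\Gamma_1,a\rho)\cong\bigoplus_{\gamma\in\Gamma_1,\ \beta\in\Gamma_2}V\big(\langle\gamma,\beta\rangle,\gamma\beta\big).\tag{8}$$
The right side does not involve $a$ or $c$, and is symmetric in $\Gamma_1$ and $\Gamma_2$. The same argument therefore identifies it with $A_{\rm orb}(M^d/\Gamma_2,a'\rho)$.

*Step 4: products.* The summand $\gamma=\beta=1$ gives a graded isomorphism $A(M^c)^\Gamma\cong A(M^d)^\Gamma$, which we scale so that it preserves $1$. By Lemma 3 and tautological linearity it is a ring isomorphism, and the isomorphisms of all the other summands are linear over it.

It remains to multiply two summands with $H\ne1$. We have
$$\dim\mathbf M-2=n^2(2g-2)+\sum_p\Big(n^2-\sum_jn_{p,j}^2\Big).$$
The same formula on $C_H$, with the Cauchy–Schwarz inequality, gives $\dim\mathbf Y_\tau-2\le(\dim\mathbf M-2)/|H|$. So such a summand lies in orbifold degrees at least
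$$\min_\tau\tfrac12(\dim\mathbf M-\dim\mathbf Y_\tau)\ge\tfrac14(\dim\mathbf M-2)>\tfrac14\dim M.\tag{9}$$
By Lemma 1, applied to each fixed locus, the orbifold rings vanish in degrees above $\frac12\dim M$. These products are therefore zero on both sides; this extends Wen's observation [29]. The two ring isomorphisms follow. The cohomological one is built from algebraic cycles, so it preserves the Hodge bigrading.

By Lemma 1, all the Chow groups involved are represented, as functors of $Z$, by Chow motives. Manin's identity principle turns (8) into an isomorphism of motives. It respects multiplication by the invariant summand, since Lemma 3 holds for every $Z$. By (9), any other product is a morphism from an effective motive, twisted by more than $\frac12\dim M$, to a sum of motives $h(F)(-l)$ with $l+\dim F\le\frac12\dim M$. Such a morphism is zero.

Finally, the de Rham space is the general fibre of the Hodge family, which is semiprojective and smooth over the line, with a fibrewise action of $\Gamma$ (see [12], [13, §6] and [7, Remark 3.1]). Apply Lemma 1 to its fixed loci. Restriction to a fibre respects the orbifold product, so the de Rham and Dolbeault algebras agree. ∎

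The hypothesis $g\ge2$ served only to make (9) strict. For $g=1$ the summands with $H\neq1$ still lie in degrees above $\frac14\dim M$ when $e$ is odd and $\dim M>0$, and the theorem holds in that case too.

Theorem 1 has no analogue for $\mathbf C^*$-equivariant cohomology. Take $n=g=2$, $c=d=1$, and trivial flags. The fixed locus in $M^1$ consists of the space of stable bundles and a curve of genus $17$, with total Betti numbers $8$ and $36$ [14]. The localized equivariant ring is thus a product of two local algebras of these dimensions. In $\hat M^1$ the curve is replaced by $C$, while the fifteen twisted sectors, each of dimension $2$, lie over the space of stable bundles. The localized orbifold ring therefore splits into factors of dimensions $38$ and $6$, and is not isomorphic to the first.
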